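# Axisymmetric stability of rotating relativistic stars: energy criterion and turning point principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study axisymmetric linear perturbations of rotating gaseous stars in general relativity, with arbitrary rotation law and entropy profile and no smallness assumption. Modulo gauge, the linearized Einstein–Euler system is reduced to a self-adjoint second order equation. It follows that the Chandrasekhar–Friedman energy criterion is sharp, and that the Morse index of the potential energy is the unstable dimension. We also prove that the relativistic Solberg–Høiland condition is necessary for stability, and we obtain a dynamical turning point principle for sequences with a fixed distribution of angular momentum.

## 1. Introduction

A neutron star is modeled, to a first approximation, by a stationary rotating solution of the Einstein–Euler system. The canonical energy of every such star is negative on some non-axisymmetric perturbations [7], but the resulting instability works by radiating angular momentum and is usually slow. Collapse to a black hole is governed by axisymmetric perturbations. Their analysis is difficult because the fluid is coupled to gravitational waves through constraints, the equations degenerate at the surface, and the gravitational kinetic energy is indefinite.

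Three stability criteria have long been in use. The first is the energy criterion of Chandrasekhar and Friedman [4] and Schutz [20]. The second is the relativistic form of the local Solberg–Høiland condition, derived by Bardeen [1] and Seguin [21] from local arguments. The third says that stability changes at extrema of the mass along a sequence of equilibria. Bisnovatyi-Kogan and Blinnikov [2] proposed it, on heuristic grounds, for sequences with a fixed distribution of angular momentum.

The strongest general result on the first criterion is due to Prabhu, Schiffrin and Wald [18]. They proved that the constrained kinetic energy is positive and obtained a Rayleigh–Ritz lower bound for the growth rate. The trial data in their method are time derivatives of other smooth perturbations. The turning point theorems of [8, 19, 22] give, for rotating stars, secular instability and not dynamical instability. Complete dynamical results are known for radial perturbations of non-rotating relativistic stars (Hadžić and Lin [10], Hao and Xu [11]). For Newtonian barotropic stars, Lin and Wang [14] proved a sharp criterion and, for slow rotation, the principle proposed in [2]. They left the relativistic case open.

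In this paper we treat all three criteria in full general relativity. We show that the axisymmetric linearized system is equivalent, modulo gauge, to
$$\ddot y+\mathcal Ty=0,$$
where $\mathcal T$ is self-adjoint and bounded below. Its negative spectral subspace has dimension $n^-(U|_{\mathcal C})$, the Morse index of the potential energy $U$ on *all* solutions of the linearized constraint. So the star has exponentially growing perturbations if and only if $U$ is negative somewhere on $\mathcal C$ (Theorem 3.1). The essential spectrum of $\mathcal T$ reaches below zero exactly when the Solberg–Høiland condition fails, and its bottom is then given by the local growth rate (Theorem 4.1). Finally, at a nondegenerate extremum of the baryon number along a sequence with fixed distributions of angular momentum and entropy, the stars on one side are exponentially unstable. Under a strict Solberg–Høiland condition and in the absence of bifurcations, the number of growing modes changes only at critical points of the baryon number, and by exactly one at such an extremum (Theorem 5.1). Rapid and differential rotation, baroclinic and toroidal stars, and ergoregions are allowed.

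We comment on the method. The splitting under the reflection $(t,\varphi)\to(-t,-\varphi)$ is that of [18]. Counting growing modes by the potential energy on the range of the operator coupling the two parities is the approach of Lin and Zeng [15], applied to systems with a Maxwell field in [13]. The main point here is to identify that range. Using a decomposition of York's type [24], we show that every solution of the Hamiltonian constraint is gauge equivalent to an admissible initial velocity. The second ingredient is one coercivity estimate, (3.16), which holds up to the vacuum boundary and is used in all three theorems. All results are linear, and the equilibria are taken as given; see [12, 16] for their existence in weak fields.

Section 2 contains the abstract facts that we need. The energy criterion is proved in Section 3, the Solberg–Høiland criterion in Section 4, and the turning point principle in Section 5.

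## 2. Separable Hamiltonian systems of second order

For a symmetric form $U$ we write $U(y)=U(y,y)$. The index $n^-(U|_{\mathcal V})\le\infty$ is the supremum of the dimensions of subspaces of $\mathcal V$ on which $U$ is negative definite. Consider
$$\frac{d}{dt}G(\dot y,y')+U(y,y')=0\qquad\text{for all }y'\in\mathcal V, \tag{2.1}$$
under the following assumptions.

**(G1)** $\mathcal V\subset\mathcal H_0$ is a dense continuous inclusion of real Hilbert spaces, and $G$ is an equivalent inner product on $\mathcal H_0$.

**(G2)** $U$ is bounded and symmetric on $\mathcal V$, and $U(y)\ge\delta\|y\|_{\mathcal V}^2-CG(y)$ for some $\delta,C>0$.

**Theorem 2.1.** *Assume (G1–2). Then $U$ is the form of a self-adjoint operator $\mathcal T$ on $(\mathcal H_0,G)$ that is bounded below, and (2.1) generates a $C^0$ group on $\mathcal V\times\mathcal H_0$. The spectral subspace of $\mathcal T$ for $(-\infty,0)$ has dimension $n^-(U|_{\mathcal V})$.*

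*i) If $U\ge0$, every solution is $O(1+|t|)$.*

*ii) Otherwise let $\Lambda^2=-\inf U(y)/G(y)$, with $\Lambda>0$. Every solution is $O(e^{\Lambda|t|})$. For each $\Lambda'<\Lambda$, some solution satisfies $G(y(t))\ge e^{2\Lambda't}G(y(0))>0$ for $t\ge0$. Every growing mode $e^{\lambda t}y$ has real $\lambda$.*

*iii) If $n^-(U|_{\mathcal V})<\infty$, there is an invariant splitting $\mathcal V\times\mathcal H_0=E^u\oplus E^c\oplus E^s$. The spaces $E^u$ and $E^s$ have dimension $n^-(U|_{\mathcal V})$ and are spanned by growing and by decaying modes. Solutions in $E^c$ are $O(1+|t|)$.*

*iv) $\inf\sigma_{ess}(\mathcal T)$ is the infimum of $\liminf U(y_k)$ over sequences in $\mathcal V$ with $G(y_k)=1$ and $y_k\rightharpoonup0$ in $\mathcal H_0$.*

**Proof.** By (G2) the form $U$ is closed and semibounded, which defines $\mathcal T$. The solution is $y(t)=\cos(t\sqrt{\mathcal T})y(0)+\mathcal T^{-1/2}\sin(t\sqrt{\mathcal T})\dot y(0)$. All claims follow from the spectral theorem and Weyl's criterion. For the lower bound in ii), take $y(t)=e^{t\sqrt{-\mathcal T}}y_0$ with $y_0$ in the spectral subspace for $[-\Lambda^2,-\Lambda'^2]$. ∎

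## 3. The linearized Einstein–Euler system

We use geometrized units and cylindrical coordinates $(\rho,\varphi,z)$ on $\mathbb R^3$, and put $\eta=\partial_\varphi$. A field is *invariant* if it is preserved by rotations about the axis and by $\varphi\to-\varphi$. Invariant vector fields are thus poloidal. All function spaces below consist of invariant fields.

The steady star has the metric
$$-N^2dt^2+\gamma+X(d\varphi-w\,dt)^2, \tag{3.1}$$
where $g=\gamma+Xd\varphi^2$ is an invariant metric on $\mathbb R^3$ and $X=g(\eta,\eta)$. The fluid moves along $\partial_t+\Omega\partial_\varphi$. Derivatives, norms and the volume element $dv$ refer to $g$.

The equation of state is a smooth function $\mathfrak h(p,s)$, the enthalpy per baryon in terms of the pressure $p>0$ and the entropy per baryon $s$. The baryon density is $n=1/\mathfrak h_p$, the adiabatic index is $\Gamma=(p\,\partial_p\ln n)^{-1}$, and the sound speed $c$ is given by $c^2=\Gamma p/(n\mathfrak h)$. Put
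$$v=\frac{\sqrt X(\Omega-w)}{N},\quad W=\frac1{\sqrt{1-v^2}},\quad D=nW,\quad j=\mathfrak hWv\sqrt X,\quad P=\frac{\Gamma p}{1-c^2v^2}.$$
Here $j$ is the angular momentum per baryon. We make three assumptions.

**(A1)** On the range of $(p,s)$ considered, $0<c\le1$, and the functions $\mathfrak h^{\pm1}$, $\Gamma^{\pm1}$, $\mathfrak h_s$, $\partial_s\ln n$, $p\,\partial_p\Gamma$, $p\,\partial_p\partial_s\ln n$ are bounded.

**(A2)** $g,N,w\in C^2(\mathbb R^3)$, $N>0$, and for $k\le2$
$$|\partial^k(g-\delta)|+|\partial^k(N-1)|+\langle x\rangle^2|\partial^kw|\lesssim\langle x\rangle^{-1-k}.$$

**(A3)** The pressure is continuous on $\mathbb R^3$, and $\mathcal B=\{p>0\}$ is bounded and nonempty. In $\mathcal B$, the functions $p,s,\Omega$ are $C^2$, the quantities $s,\Omega,\nabla s,\nabla\Omega$ are bounded, $\sup|v|<1$, and $n^2/p\in L^{3/2}(\mathcal B)$.

The last condition holds, for example, if near the surface $p\asymp n^{\gamma_0}$ with $1<\gamma_0\le2$.

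Let $m(p,s,j,X)=(\mathfrak h(p,s)^2+j^2/X)^{1/2}$, so that $m=\mathfrak hW$. Differentiation gives
$$Dm_p=1,\qquad Dm_{pp}=-\frac1P,\qquad Xm_X=-\frac{mv^2}2,\qquad DXm_{pX}=\frac{v^2}2. \tag{3.2}$$
A ring of fluid with given $(s,j)$, placed at $x$ under the ambient pressure, has energy per baryon
$$\Psi(x;s,j)=N(x)\,m(p(x),s,j,X(x))+w(x)j. \tag{3.3}$$
Let $\nabla'$ be the derivative in $x$ with $(s,j)$ frozen. The steady Euler equation is $\nabla'\Psi=0$ at $(s,j)=(s(x),j(x))$. Differentiating it, we obtain the *Solberg–Høiland form* on poloidal vectors,
$$\mathcal M:=\nabla'^2\Psi=-\nabla'\Psi_s\otimes\nabla s-\nabla'\Psi_j\otimes\nabla j. \tag{3.4}$$

We have $X\asymp\rho^2$ and $|\nabla X|\lesssim\rho$. In $\mathcal B$, the Euler equation and (A1–3) give
$$P\asymp p,\quad D\asymp n,\quad|\nabla p|\lesssim n,\quad|j|+\rho|\nabla j|\lesssim\rho^2,\quad|m_s|+|m_j|+D|m_{ps}|+D|m_{pj}|\lesssim1. \tag{3.5}$$
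Hence $\nabla'\Psi_s$, $\rho\nabla'\Psi_j$ and $\mathcal M$ are bounded. Also $|\nabla D|\lesssim n^2/p+n$, so that $p,D\in W^{1,1}(\mathbb R^3)$.

**The Hamiltonian.** We use the ADM Hamiltonian with the fluid in Lagrangian variables (see [3]). A general axisymmetric metric on a slice is $\gamma+X(d\varphi+a)^2$, with $a$ a poloidal one-form. With $g=\gamma+Xd\varphi^2$ as before, its scalar curvature is $R(g)-\frac12X|\operatorname{curl}a|^2$. In the coframe adapted to $d\varphi+a$, the second fundamental form $\mathrm{II}$ consists of an invariant tensor $k$ and the poloidal part $8\pi E$ of $\mathrm{II}(\eta,\cdot)$. The fluid momentum per baryon is $\mathfrak p+j\,d\varphi$, with $\mathfrak p$ poloidal.

As positions $Q$ we take $g$, the density $E\,dv$, and the poloidal positions of the fluid elements. The conjugate momenta are $\Xi=(-(k-g\operatorname{tr}k)\,dv/16\pi,\ a,\ \mathfrak p)$. Each fluid element keeps its baryon number, $s$ and $j$, so $D\,dv$, $s$ and $j$ are determined by $Q$. For $\Xi=0$ the energy density is $Dm-p$. Here $p$ is fixed by $Dm_p=1$, which makes $Dm-p$ stationary in $p$. With $M$ the ADM mass, define
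$$V=M+\int(N\mathscr C+w\mathscr G),\qquad\mathscr C=\Big(\frac{8\pi|E|^2}X-\frac{R(g)}{16\pi}+Dm-p\Big)dv,\qquad\mathscr G=(jD-\operatorname{div}E)\,dv. \tag{3.6}$$
For lapse $N$ and shift $Y-w\eta$, with $Y$ poloidal, the Hamiltonian up to terms of order four in $\Xi$ is
$$H=V+\int N\Big(\frac{|k|^2-(\operatorname{tr}k)^2}{16\pi}+\frac{X|\operatorname{curl}a|^2}{32\pi}+\frac{D|\mathfrak p-ja|^2}{2m}\Big)dv+\langle\Xi,L_YQ\rangle. \tag{3.7}$$
The steady star has $\Xi=0$, $Y=0$ and $\mathscr C=\mathscr G=0$, and it is a critical point of $V$. In particular $\nabla w=-16\pi NE/X$.

A perturbation of $Q$ with $\delta\mathscr G=0$ is a triple $q=(h,\chi,\xi)$. Here $\delta g=h$, $\xi$ is the displacement, and
$$\begin{gathered}\delta(E\,dv)=e\,dv,\qquad e=-jD\xi+\frac1{16\pi}\operatorname{curl}(\chi\eta),\\ \delta(D\,dv)=\varrho\,dv,\qquad\varrho=-\operatorname{div}(D\xi),\qquad\delta s=-\xi\cdot\nabla s,\qquad\delta j=-\xi\cdot\nabla j.\end{gathered} \tag{3.8}$$
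Let $\theta=h(\eta,\eta)/X$. Linearizing $Dm_p=1$ gives $\delta p=P\sigma$, where
$$\begin{aligned}\sigma&=\frac\varrho D+D(m_{ps}\delta s+m_{pj}\delta j)+\frac{v^2\theta-\operatorname{tr}h}2\\&=-\operatorname{div}\xi+\xi\cdot\Big(\frac{v^2\nabla X}{2X}-\frac{\nabla p}P\Big)+\frac{v^2\theta-\operatorname{tr}h}2.\end{aligned} \tag{3.9}$$
The *potential energy* $U(q)$ is the second variation of $V$ with $N$ and $w$ held fixed. The Lie derivative $L_YQ$ corresponds to the triple $q_Y$ below, and the kinetic energy is given by the indefinite form $G$:
$$\begin{gathered}q_Y=(L_Yg,\chi_Y,-Y),\qquad\chi_Y=-\frac{\eta\cdot(\nabla w\times Y)}N,\\ G(q)=\int\Big(\frac{|h|^2-(\operatorname{tr}h)^2}{32\pi N}+\frac{\chi^2}{16\pi N}+\frac{Dm}N|\xi|^2\Big)dv.\end{gathered} \tag{3.10}$$

Put $r=(-2Nk,\ N\eta\cdot\operatorname{curl}a,\ N(\mathfrak p-ja)/m)$. By (3.8), the pairing of $\Xi$ with a variation $q'$ is $G(r,q')$. With $\alpha=\delta N$, the linearized Hamilton equations and constraints are therefore
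$$\begin{gathered}\dot q=r+q_Y,\qquad\delta\mathscr C(q)=0,\qquad G(r,q_Z)=0\ \text{ for all }Z,\\ \frac d{dt}G(r,q')+U(q,q')+\langle\delta\mathscr C(q'),\alpha\rangle=0\ \text{ for all }q'.\end{gathered} \tag{3.11}$$
The momenta are recovered from $r$, up to adding a gradient to $a$, which is a change of the coordinate $\varphi$. The equation for $\dot a$ then determines $\delta w$. The momentum constraint in (3.11) says that $J(r)=0$, where $G(q,q_Z)=-\int Z\cdot J(q)\,dv$ and
$$J(q)=\frac1{16\pi}\operatorname{div}\frac{h-g\operatorname{tr}h}N+\frac{\chi\,\eta\times\nabla w}{16\pi N^2}+\frac{Dm}N\xi. \tag{3.12}$$

**Remark 3.1.** We have left out perturbations that change the baryon number, $s$ or $j$ of a fluid element. Such changes are constant in time, so they vanish for every growing mode and for the time derivative of every solution. Since $\Xi=0$ in the steady state, a change of slicing or of $\varphi$ leaves $q$ unchanged. The gauge freedom in $q$ is thus $q\mapsto q+q_Y$.

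**Function spaces.** From now on we omit $dv$. Let $\|\cdot\|$ be the $L^2$ norm, let $\dot H^1$ be the completion of $C_c^\infty$ under $\|\nabla\cdot\|$, and let $\|\cdot\|_{-1}$ be the dual norm. Let $\mathcal D$ consist of the compactly supported $C^2$ triples with $\chi$ supported off the axis and $\xi$ supported in $\mathcal B$. Define $\mathcal H$ and $\mathcal E$ as the closures of $\mathcal D$ under
$$\|q\|_{\mathcal H}^2=\int|h|^2+\chi^2+D|\xi|^2,\qquad\|q\|_{\mathcal E}^2=\|q\|_{\mathcal H}^2+\int|\nabla h|^2+|\nabla\chi|^2+\frac{\chi^2}X+P\sigma^2.$$
A *finite energy solution* of (3.11) has $q\in C(\mathbb R;\mathcal E)\cap C^1(\mathbb R;\mathcal H)$ and $Y,\alpha\in C(\mathbb R;\dot H^1)$, with test triples $q'\in\mathcal E$.

Let $\mathcal S(\xi)=(\delta s)^2+(\delta j)^2/X$, and let $|\mathcal M|$ be the absolute value of $\mathcal M$ as a symmetric endomorphism. We also use
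$$\|q\|_*^2=\int|\nabla h|^2+\frac{|e|^2}X+P\sigma^2+D\mathcal S(\xi)+D|\mathcal M|(\xi,\xi),\qquad\|h\|_K^2=\int K|h|^2,$$
where $K=\langle x\rangle^{-3}+1_{\mathcal B}\,n^2/p$. Since $K\in L^{3/2}$, the norm $\|\cdot\|_K$ is compact on $\dot H^1$, and $\|h\|_K\le\varepsilon\|\nabla h\|+C_\varepsilon\|h\|$.

Note that $\operatorname{curl}(\chi\eta)=\nabla(X\chi)\times\eta/X$. We apply Hardy's inequality $\int\omega^2\rho^{-6}dx\le\frac14\int(\partial_\rho\omega)^2\rho^{-4}dx$ to $\omega=X\chi$ and use (3.5). This gives
$$\int|\nabla\chi|^2+\frac{\chi^2}X\asymp\int\frac{|\operatorname{curl}(\chi\eta)|^2}X,\qquad\|q\|_*\lesssim\|q\|_{\mathcal E}\lesssim\|q\|_*+\|q\|_{\mathcal H}. \tag{3.13}$$
Finally, $h^\circ$ is the trace-free part of $h$, $q^\circ=(h^\circ,\chi,\xi)$, and $\psi g$ also denotes the triple $(\psi g,0,0)$.

**Lemma 3.1.** *For $q\in\mathcal D$,*
$$\begin{aligned}U(q)={}&\frac1{16\pi}\int N\Big(\frac12|\nabla h|^2-|\operatorname{div}h|^2+\operatorname{div}h\cdot\nabla\operatorname{tr}h-\frac12|\nabla\operatorname{tr}h|^2\Big)\\&+\int\Big(\frac{16\pi N|e|^2}X+NP\sigma^2+D\mathcal M(\xi,\xi)\Big)+\mathcal R(q,q),\end{aligned} \tag{3.14}$$
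$$\langle\delta\mathscr C(q),\alpha\rangle=\frac1{16\pi}\int\nabla\alpha\cdot(\operatorname{div}h-\nabla\operatorname{tr}h)+O(\|\alpha\|_K\|q\|_*), \tag{3.15}$$
*where $|\mathcal R(q,q')|\lesssim\|h\|_K\|q'\|_*+\|h'\|_K\|q\|_*$. Thus $U$ and $\delta\mathscr C$ are bounded with respect to $\|\cdot\|_*$ and extend by continuity. Moreover,*
$$\begin{aligned}U(q)\ge{}&\delta\int\Big(|\nabla h|^2+\frac{|e|^2}X+P\sigma^2\Big)+\int D\mathcal M(\xi,\xi)\\&-C\big(\|h\|_K\|q\|_*+\|\operatorname{div}h^\circ\|^2+\|\delta\mathscr C(q)\|_{-1}^2\big).\end{aligned} \tag{3.16}$$

**Proof.** The second variation of $-\frac1{16\pi}\int NR\,dv$ is the first line of (3.14), plus terms bounded by $|\nabla N||h||\nabla h|$ and $(|\nabla^2N|+|\mathrm{Riem}|)|h|^2$. By (A2) these belong to $\mathcal R$. The term containing $|E|^2$ gives $16\pi N|e|^2/X$. Its other contributions belong to $\mathcal R$, because $|E|/\sqrt X\lesssim\langle x\rangle^{-3}$ and $|\theta|\le|h|$. The term $w\operatorname{div}E\,dv$ is linear in $E\,dv$.

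The rest of $V$ is the stationary value in $p$ of $F=\int\Psi D\,dv-\int Np\,dv$. The first integral is a sum over fluid elements, each with its own $(s,j)$. Move the elements by the flow of $\xi$, and replace $g$ by $g+\tau h$ and $p$ by $p+\tau p_1$. Put $\Psi^1=N(m_pp_1+Xm_X\theta)$. Since $\nabla'\Psi=0$,
$$\frac{d^2F}{d\tau^2}=\int D\big(\mathcal M(\xi,\xi)+2\xi\cdot\nabla'\Psi^1\big)+\int N\big(Dm_{pp}p_1^2+2DXm_{pX}p_1\theta-p_1\operatorname{tr}h\big)+O(\|h\|_K^2).$$
Integration by parts gives
$$\int D\xi\cdot\nabla'\Psi^1=\int\varrho\Psi^1+D\Psi^1_s\,\delta s+D\Psi^1_j\,\delta j.$$
By (3.2) and (3.9), the terms containing $p_1$ add up to $\int N(2p_1\sigma-p_1^2/P)$, whose stationary value is $\int NP\sigma^2$. Each remaining coupling term is $\theta$ times a bounded multiple of $\varrho$, $D\delta s$ or $D\delta j$. By (3.5) and (3.9),
$$|\varrho|\lesssim D(|\sigma|+|h|+|\delta s|+|\delta j|),\qquad\int D|\sigma||h|\lesssim\|h\|_K\Big(\int P\sigma^2\Big)^{1/2}.$$
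So these terms belong to $\mathcal R$, which proves (3.14).

The same bounds give (3.15). Indeed, apart from $-(\operatorname{div}\operatorname{div}h-\Delta\operatorname{tr}h)/16\pi$, the density $\delta\mathscr C$ consists of $16\pi E\cdot e/X$, $m\varrho$, $D(m_s\delta s+m_j\delta j)$ and terms $O(\langle x\rangle^{-3}|h|)$.

Now write $h=h^\circ+\psi g$. The bracket in the first line of (3.14) equals
$$\tfrac12|\nabla h^\circ|^2-|\nabla\psi|^2-|\operatorname{div}h^\circ|^2+\operatorname{div}h^\circ\cdot\nabla\psi.$$
Since $\operatorname{div}h-\nabla\operatorname{tr}h=\operatorname{div}h^\circ-2\nabla\psi$, taking $\alpha=\psi$ in (3.15) gives
$$\|\nabla\psi\|^2\lesssim\|\operatorname{div}h^\circ\|^2+\|\delta\mathscr C(q)\|_{-1}^2+\|h\|_K\|q\|_*.$$
These two facts imply (3.16). ∎

Let $\mathcal Y=\{Y\in\dot H^1:\nabla^2Y\in L^2\}$, which embeds in $L^\infty$.

**Lemma 3.2.** *The map $Y\mapsto q_Y$ is bounded from $\dot H^1$ to $\mathcal H$ and from $\mathcal Y$ to $\mathcal E$. For $Y\in\mathcal Y$, $q\in\mathcal E$ and $\alpha\in C_c^\infty$,*
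$$\delta\mathscr C(q_Y)=0,\qquad U(q_Y,q)=-\langle\delta\mathscr C(q),Y\cdot\nabla N\rangle, \tag{3.17}$$
$$\langle\delta\mathscr C(q),\alpha\rangle=-G(q,q_Z),\qquad Z=N\nabla\alpha-\alpha\nabla N. \tag{3.18}$$
*Moreover, $\psi\mapsto\delta\mathscr C(\psi g)$ is an isomorphism of $\dot H^1$ onto its dual, given by*
$$\langle\delta\mathscr C(\psi g),\alpha\rangle=-\frac1{8\pi}\int N^2\,\nabla\frac\psi N\cdot\nabla\frac\alpha N. \tag{3.19}$$

**Proof.** By (3.9), $\sigma(q_Y)=Y\cdot\nabla p/P$, so $\int P\sigma^2\lesssim\|Y\|_\infty^2\int n^2/p$. The bounds for $L_Yg$ and $\chi_Y$ follow from (A2) and Hardy's inequality.

To see that $q_Y$ lies in the closure of $\mathcal D$, first cut off $\chi_Y$ near the axis, using $\chi_Y/\rho\in L^2$. Then multiply the displacement by $\zeta(kp)$, where $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. The error tends to zero, because
$$\int P|\nabla\zeta(kp)|^2\lesssim\int_{0<p<2/k}\frac{n^2}p\to0.$$

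By density it suffices to prove the identities for $Y\in C_c^\infty$ and $q\in\mathcal D$. The pull-back of $(Q,N,w)$ by the flow of $Y$ is again a critical point of $V$ with $\mathscr C=0$. Write these equations in weak form, with at most one derivative on $g$ and $N$, and differentiate along the flow. This is allowed because $g,N,w\in C^2$ and $p,D\in W^{1,1}$. Since $\delta\mathscr G(q)=0$, we obtain (3.17).

For (3.18), put $\alpha=Nu$, so that $Z=N^2\nabla u$. We compute the contributions of $h$, $e$ and $\xi$ to the left side.

The coefficient of $h$ is $-(\nabla^2\alpha-g\Delta\alpha)/16\pi$ plus $\alpha$ times a fixed tensor. It vanishes for $\alpha=N$, since the star is a critical point of $V$. As $L_Zg=2(N\nabla^2\alpha-\alpha\nabla^2N)$, this coefficient equals $-(L_Zg-g\operatorname{tr}L_Zg)/(32\pi N)$.

The contribution of $e$ is
$$\int\frac{16\pi\alpha E\cdot e}X=-\int u\nabla w\cdot e=\int ujD\,\xi\cdot\nabla w-\int\frac{\chi\chi_Z}{16\pi N}.$$
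Since $\alpha m=u(\Psi-wj)$ and $\nabla'\Psi=0$, the contribution of $\xi$ is
$$\int D\xi\cdot\nabla'(\alpha m)=\int\frac{Dm}N\xi\cdot Z-\int ujD\,\xi\cdot\nabla w.$$
The three contributions add up to $-G(q,q_Z)$.

For $q=\psi g$, the right side of (3.18) is $\int\psi\operatorname{div}Z/(8\pi N)$, which gives (3.19). Multiplication by $N$ is an isomorphism of $\dot H^1$, so the last claim follows. ∎

Define
$$\mathcal H_0=\{q\in\mathcal H:\operatorname{tr}h=0,\ J(q)=0\},\qquad\mathcal V=\mathcal H_0\cap\mathcal E,\qquad\mathcal C=\{q\in\mathcal E:\delta\mathscr C(q)=0\}.$$
Thus $\mathcal H_0$ is the space of admissible velocities in maximal slicing. By (3.18), $\mathcal V\subset\mathcal C$.

**Lemma 3.3.** *Every $q\in\mathcal H$ has a unique decomposition*
$$q=\Pi q+q_Y+\psi g,\qquad\Pi q\in\mathcal H_0,\quad Y\in\dot H^1,\quad\psi\in L^2. \tag{3.20}$$
*The projection $\Pi$ is bounded on $\mathcal H$ and on $\mathcal E$, and $G(\Pi q)\le G(q^\circ)$. If $q\in\mathcal E$, then $Y\in\mathcal Y$, $\psi\in H^1$ and $\|\nabla\psi\|\lesssim\|\delta\mathscr C(q)\|_{-1}$. In particular,*
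$$\mathcal C=\mathcal V\oplus\{q_Y:Y\in\mathcal Y\},\qquad U(q)=U(\Pi q)\ \text{ on }\mathcal C.$$
*There is also a bounded linear map $q\mapsto\tilde Y$ from $\mathcal E$ to $\mathcal Y$ such that $\operatorname{div}(h-L_{\tilde Y}g)^\circ=0$.*

**Proof.** We have
$$\frac12\|(L_Yg)^\circ\|^2=\int|\nabla Y|^2+\frac13(\operatorname{div}Y)^2-\mathrm{Ric}(Y,Y),$$
and the last term is compact on $\dot H^1$. An asymptotically flat metric of class $W^{2,\bar p}$, $\bar p>3$, has no nonzero conformal Killing field that decays at infinity ([17, Theorem 6.4]; see [5] for smooth metrics). Hence $\|\nabla Y\|\lesssim\|(L_Yg)^\circ\|$.

The form $G$ is coercive on triples with $\operatorname{tr}h=0$. By Lax–Milgram, there is a unique $Y\in\dot H^1$ with
$$G(q^\circ-q_Y^\circ,\,q_Z^\circ)=0\qquad\text{for all }Z\in\dot H^1.$$
This equation says exactly that $\Pi q:=q^\circ-q_Y^\circ$ lies in $\mathcal H_0$. It gives (3.20) with $3\psi=\operatorname{tr}h-2\operatorname{div}Y$, and also $G(\Pi q)\le G(q^\circ)$.

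Let $q\in\mathcal E$. By (3.12), the equation $J(\Pi q)=0$ is a uniformly elliptic system $\operatorname{div}((L_Yg)^\circ/N)=F$, with $\|F\|\lesssim\|q\|_{\mathcal E}$. Thus $\|Y\|_{\mathcal Y}\lesssim\|q\|_{\mathcal E}$, and all three terms of (3.20) are bounded in $\mathcal E$. The first two lie in $\mathcal C$, so $\delta\mathscr C(\psi g)=\delta\mathscr C(q)$. Now (3.19) bounds $\nabla\psi$, and (3.17) gives $U(q)=U(\Pi q)$ on $\mathcal C$.

The field $\tilde Y$ is obtained in the same way from $\operatorname{div}(L_{\tilde Y}g)^\circ=\operatorname{div}h^\circ$. ∎

**Theorem 3.1.** *Assume (A1–3). Then $(\mathcal V,\mathcal H_0,G,U)$ satisfies (G1–2). If $q$ is a finite energy solution of (3.11), then its gauge invariant part $y=\Pi q$ solves (2.1). Conversely, every solution of (2.1) is a finite energy solution of (3.11) with $Y=0$.*

*Thus Theorem 2.1 applies, and the unstable dimension is*
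$$n^u:=n^-(U|_{\mathcal V})=n^-(U|_{\mathcal C}).$$
*If $U\ge0$ on $\mathcal C$, all solutions grow at most linearly modulo gauge. Otherwise there are exponentially growing solutions, and the supremum $\Lambda$ of their growth rates is given by*
$$\Lambda^2=\sup\Big\{-\frac{U(q)}{G(\Pi q)}:\ q\in\mathcal C,\ \Pi q\ne0\Big\}.$$

**Proof.** The space $\Pi\mathcal D\subset\mathcal V$ is dense in $\mathcal H_0$, which gives (G1). For $y=(h,\chi,\xi)\in\mathcal V$ we have $\delta\mathscr C(y)=0$, and $\|\operatorname{div}h\|\lesssim\|y\|_{\mathcal H}$ by (3.12). Then (3.16), (3.13) and the bound $\|h\|_K\le\varepsilon\|\nabla h\|+C_\varepsilon\|h\|$ give (G2).

Let $q$ solve (3.11), and test with $y'\in\mathcal V$. Since $y'$ is $G$-orthogonal to every $q_Z$ and every $\psi g$, we have $G(r,y')=G(\Pi\dot q,y')$. Also $\delta\mathscr C(y')=0$, and $U(q,y')=U(\Pi q,y')$ by (3.17). So $\Pi q$ solves (2.1).

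Conversely, let $y$ solve (2.1), and put $q=y$, $r=\dot y$, $Y=0$. Both constraints hold. Decompose a test triple $q'\in\mathcal E$ by (3.20). The last equation of (3.11) holds for $\Pi q'$ by (2.1), and for the gauge part by (3.17), whatever $\alpha$ is. For the conformal part it reads
$$U(y,\psi g)+\langle\delta\mathscr C(\psi g),\alpha\rangle=0\qquad\text{for all }\psi\in H^1.$$
By Lemma 3.1, $|U(y,\psi g)|\lesssim\|y\|_*\|\nabla\psi\|$. So (3.19) gives a unique solution $\alpha(t)\in\dot H^1$, which is continuous in $t$.

The formulas for $n^u$ and $\Lambda$ follow from Lemma 3.3. ∎

## 4. The Solberg–Høiland criterion

The Solberg–Høiland condition is $\mathcal M\ge0$. In the Newtonian limit, (3.4) becomes the classical form
$$-\partial_s(1/n)\,\nabla p\otimes\nabla s+\rho^{-3}\,\nabla\rho\otimes\nabla(j^2).$$
Define
$$\lambda_{loc}=\inf\frac{N\,\mathcal M(\xi,\xi)}{m|\xi|^2},$$
where the infimum is over points of $\mathcal B$ off the axis and poloidal vectors $\xi\ne0$. We call the condition *strict* if $\mathcal M(\xi,\xi)\ge\delta\,\mathcal S(\xi)$ for some $\delta>0$.

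For example, consider a uniformly rotating isentropic star. Since $\Psi_j=\Omega$ is constant, (3.4) gives $\mathcal M=N\mathfrak h^2X^{-1}m^{-3}\,\nabla j\otimes\nabla j$. So the strict condition holds.

**Theorem 4.1.** *Assume (A1–3). Then*
$$\min\{0,\inf\sigma_{ess}(\mathcal T)\}=\min\{0,\lambda_{loc}\}. \tag{4.1}$$

*i) If $\mathcal M$ has a negative direction at some point, the star is exponentially unstable, with $n^u=\infty$ and $\Lambda\ge\sqrt{-\lambda_{loc}}$.*

*ii) If $\mathcal M\ge0$, the negative spectrum of $\mathcal T$ is discrete, and $n^u$ is the number of growing modes counted with multiplicity.*

*iii) If the strict condition holds, then $n^u<\infty$, and the trichotomy of Theorem 2.1 iii) holds.*

**Proof.** We first prove the inequality $\ge$ in (4.1). Let $y_k=(h_k,\chi_k,\xi_k)\in\mathcal V$ satisfy $G(y_k)=1$ and $y_k\rightharpoonup0$, with $U(y_k)$ bounded. By (G2), $y_k\rightharpoonup0$ in $\mathcal E$. The fields $\tilde Y_k$ of Lemma 3.3 then tend weakly to zero in $\mathcal Y$, and hence uniformly to zero on $\mathcal B$.

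The triples $y_k-q_{\tilde Y_k}\in\mathcal C$ tend weakly to zero in $\mathcal E$, so the $K$-norms of their metric parts tend to zero. Applying (3.16) to them gives
$$U(y_k)=U(y_k-q_{\tilde Y_k})\ge\int D\mathcal M(\xi_k,\xi_k)-o(1)\ge\min\{0,\lambda_{loc}\}-o(1).$$
Now use Theorem 2.1 iv).

For the reverse inequality, suppose $\lambda_{loc}<\lambda<0$. Choose a small ring in $\mathcal B$, off the axis, and a poloidal field $A_0$ with constant components in $(\rho,z)$, such that $N\mathcal M(A_0,A_0)<\lambda m|A_0|^2$ on the ring. Let $A\not\equiv0$ be $A_0$ times a smooth cutoff supported in the ring. Let $l\ne0$ be a linear function of $(\rho,z)$ with $dl(A_0)=0$.

Choose a poloidal field $B$ and a function $b$, both of class $C^1$ and supported in the ring, with
$$dl(B)=A\cdot\Big(\frac{v^2\nabla X}{2X}-\frac{\nabla p}P\Big)-\operatorname{div}A,\qquad b\,\nabla l\times\eta=16\pi jDA.$$
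The second equation is solvable because $\nabla l\times\eta$ is a nonzero multiple of $A_0$. Define
$$q_k=\big(0,\ k^{-1}b\sin kl,\ A\cos kl+k^{-1}B\sin kl\big).$$
By (3.8) and (3.9), $e$ and $\sigma$ are $O(1/k)$. The sequence $q_k$ tends weakly to zero in $\mathcal E$, and (3.14) gives
$$U(q_k)\le\lambda G(q_k)+o(1),\qquad G(q_k)\to\frac12\int\frac{Dm}N|A|^2>0.$$

By (3.15) and the compactness of $\|\cdot\|_K$, the operator $\delta\mathscr C$ is compact on triples with $h=0$. So $\|\delta\mathscr C(q_k)\|_{-1}\to0$, and the conformal part of $q_k$ in (3.20) tends to zero in $\dot H^1$. Hence $U(\Pi q_k)=U(q_k)+o(1)$.

By (G2), $G(\Pi q_k)$ stays away from zero. Since $G(\Pi q_k)\le G(q_k)$ and $\lambda<0$, we get
$$\limsup\frac{U(\Pi q_k)}{G(\Pi q_k)}\le\lambda.$$
As $\Pi q_k\rightharpoonup0$, Theorem 2.1 iv) gives $\inf\sigma_{ess}(\mathcal T)\le\lambda$. This proves (4.1), and with it i) and ii).

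Under the strict condition, (3.16) becomes
$$U(q)\ge\delta'\|q\|_*^2-C\big(\|h\|_K^2+\|\operatorname{div}h^\circ\|^2+\|\delta\mathscr C(q)\|_{-1}^2\big). \tag{4.2}$$
By Lemma 3.3, $n^u$ can be computed on the triples in $\mathcal C$ with $\operatorname{div}h^\circ=0$. By compactness, $C\|h\|_K^2\le\delta'\|\nabla h\|^2$ on a subspace of finite codimension, and $U\ge0$ there. This proves iii). ∎

## 5. The turning point principle

Consider a family of stars satisfying (A1–3), with the same equation of state, depending on a parameter $\kappa$ in an interval. Let $\mathcal N(\kappa)$ be the total baryon number. A prime on $\mathcal N$, $M$ or $\mu$ denotes $d/d\kappa$. We assume that the distributions of entropy and angular momentum are fixed, in the following sense.

**(F1)** In suitable $\kappa$-dependent coordinates, $\mathcal B$, $s$, $D\,dv/\mathcal N$ and $j/f(\mathcal N)$ are independent of $\kappa$, where $f>0$ is a given $C^2$ function. In these coordinates, $\mathcal N$ is $C^1$ in $\kappa$, and so is $(g,N,w)$ with respect to the weighted norms in (A2).

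The choice $f=1/\mathcal N$ gives constant total angular momentum, as in [2]. By (A1) and the relation $Dm_p=1$, the function $\ln p$ is $C^1$ in $\kappa$ with values in $L^\infty(\mathcal B)$.

Put $\beta=\mathcal Nf(\mathcal N)$, and use $E\,dv/\beta$ as a position variable. Then $\mathscr G/\beta$ does not depend on $\mathcal N$, and $V$ is a function of $(Q,\mathcal N)$ with
$$\partial_{\mathcal N}\mathscr C=\Big(\frac{\beta_{\mathcal N}}\beta\frac{16\pi|E|^2}X+\frac{Dm}{\mathcal N}+\frac{f_{\mathcal N}}fDjm_j\Big)dv.$$
Define the mean chemical potential
$$\mu=\int N\partial_{\mathcal N}\mathscr C=\frac1{\mathcal N}\int\Psi D+\frac{f_{\mathcal N}}f\int\Omega jD.$$
The first law [1] reads $M'=\mu\mathcal N'$. For $f=1/\mathcal N$, $\mu$ is the baryon average of $N\mathfrak h/W>0$, so $M$ and $\mathcal N$ have the same extrema.

Changing $\mathcal N$ produces metric perturbations of order $1/|x|$, which are not in $L^2$. We therefore work in the completion $\mathcal E_*$ of $\mathcal E$ under $\|\cdot\|_*$, with null vectors divided out. Let $\mathcal C_*$ be the kernel of $\delta\mathscr C$ in $\mathcal E_*$. For $\hat q=(q,\nu)\in\mathcal E_*\times\mathbb R$, the second variation of $V$ in $(Q,\mathcal N)$ is
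$$\hat U(\hat q)=U(q)+2\nu\,\ell(q)+\nu^2\int N\partial_{\mathcal N}^2\mathscr C,\qquad\ell(q)=\int N\,\delta(\partial_{\mathcal N}\mathscr C)(q).$$
The functional $\ell$ is bounded, since $\|q\|_*$ controls the $L^1$ norms of $\varrho$, $\delta p$, $D\delta s$ and $D\delta j$. Let
$$\hat{\mathcal C}=\{(q,\nu):\ \delta\mathscr C(q)+\nu\,\partial_{\mathcal N}\mathscr C=0\}.$$
We identify $\mathcal C_*$ with the subspace $\nu=0$ of $\hat{\mathcal C}$.

The tangent to the family is $\hat t=(t,\mathcal N')$, where $t=(\partial_\kappa g,\chi,0)$ and
$$\frac1{16\pi}\operatorname{curl}(\chi\eta)\,dv=\beta\,\partial_\kappa(E\,dv/\beta).$$
The field on the right is divergence free and $O(\rho^2\langle x\rangle^{-4})$. We choose its stream function $X\chi$ to vanish on the axis. Hardy's inequality then allows us to cut it off near the axis and near infinity, so $t\in\mathcal E_*$.

Finally, let $\mathcal Y_*$ be the completion of $C_c^\infty$ under $\|\langle x\rangle^{-2}Y\|+\|\langle x\rangle^{-1}\nabla Y\|+\|\nabla^2Y\|$. The estimates in Lemma 3.2 show that $Y\mapsto q_Y$ is bounded from $\mathcal Y_*$ to $\mathcal C_*$. Let $\mathcal G_*$ be its range.

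**Lemma 5.1.** *Assume (F1). Then $n^u=n^-(U|_{\mathcal C_*})$. Moreover, $\hat t\in\hat{\mathcal C}$, and for all $\hat q=(q,\nu)\in\hat{\mathcal C}$ and $q_Y\in\mathcal G_*$,*
$$\hat U(\hat t,\hat q)=\mu'\nu,\qquad\hat U(q_Y,\hat q)=0. \tag{5.1}$$

**Proof.** Suppose $q_k\in\mathcal E$ converges to $q\in\mathcal C_*$. By Lemma 3.3, the conformal parts $\psi_kg$ of $q_k$ tend to zero in $\mathcal E_*$, and $q_k-\psi_kg\in\mathcal C$. So $\mathcal C$ is dense in $\mathcal C_*$, and the two indices agree.

Differentiating $\mathscr C=0$ in $\kappa$ gives $\hat t\in\hat{\mathcal C}$. Differentiating the steady equations and the definition of $\mu$ gives
$$U(t,q)+\mathcal N'\ell(q)+\langle\delta\mathscr C(q),\partial_\kappa N\rangle=0,$$
$$\ell(t)+\mathcal N'\int N\partial_{\mathcal N}^2\mathscr C+\int\partial_\kappa N\,\partial_{\mathcal N}\mathscr C=\mu'.$$
The first identity holds for $q\in\mathcal D$, and extends to $\mathcal E_*$ because $\partial_\kappa N\in\dot H^1$. Adding $\nu$ times the second identity to the first proves the first part of (5.1).

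The second part follows from (3.17) and
$$\ell(q_Y)=\int NL_Y(\partial_{\mathcal N}\mathscr C)=-\int(Y\cdot\nabla N)\,\partial_{\mathcal N}\mathscr C.\qquad∎$$

To count modes exactly we need two more assumptions.

**(F2)** For each $\kappa$ we have $\mathcal M_\kappa(\xi,\xi)\asymp\mathcal S(\xi)$ uniformly in $\mathcal B$, and $|\mathcal M_{\tilde\kappa}(\xi,\xi)-\mathcal M_\kappa(\xi,\xi)|\le o(1)\,\mathcal S(\xi)$ as $\tilde\kappa\to\kappa$.

**(F3)** For each $\kappa$, every $\hat q\in\hat{\mathcal C}$ that is $\hat U$-orthogonal to $\mathcal C_*$ lies in $\mathcal G_*+\mathbb R\hat t$.

By (3.19), the elements considered in (F3) are the time-independent solutions of the linearized equations with the prescribed distributions of $s$ and $j$. So (F3) excludes bifurcation from the family at the linear level.

**Lemma 5.2.** *Assume (F1–2). Let $F_\kappa$ be either $U$ on $\mathcal C_*$ or $\hat U$ on $\hat{\mathcal C}$. Then $n^-(F_\kappa)$ is finite. If the kernel of $F_{\kappa_0}$ is $\mathcal G_*$, then $n^-(F_\kappa)$ is constant near $\kappa_0$.*

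**Proof.** We first fix the gauge. The operator $Y\mapsto\operatorname{div}(L_Yg)^\circ$ is an isomorphism between weighted Sobolev spaces for decay rates of $Y$ in $(-1,0)$ [17]. Raising the rate past $0$ keeps it surjective and adds the asymptotically constant solutions to its kernel [6]. The space $\mathcal Y_*$ has rate $1/2$. So the operator maps $\mathcal Y_*$ onto $L^2$, and its kernel is spanned by one invariant field $Y_0$, which tends to $\partial_z$ at infinity.

We have $q_{Y_0}\ne0$ in $\mathcal E_*$. Otherwise $Y_0$ would be a Killing field preserving $D$, and would have a bounded orbit in the set where $D$ is maximal. All its orbits would then be bounded, which is impossible since $Y_0\to\partial_z$.

Let $\mathcal Z_\kappa$ be the subspace of the domain of $F_\kappa$ on which $\operatorname{div}h^\circ=0$. We have shown that this domain is $\mathcal Z_\kappa+\mathcal G_*$, and that $\mathcal Z_\kappa\cap\mathcal G_*$ is a line. By (5.1), $n^-(F_\kappa)$ can be computed on $\mathcal Z_\kappa$. The kernel of $F_\kappa|_{\mathcal Z_\kappa}$ has dimension at least one, and exactly one at $\kappa_0$.

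Put $[\hat q]^2=\|h\|_K^2+\nu^2$, a compact seminorm. By (4.2),
$$\|q\|_*^2+\nu^2\lesssim F_\kappa(\hat q)+C[\hat q]^2\qquad\text{on }\mathcal Z_\kappa. \tag{5.2}$$
Hence the index and the kernel on $\mathcal Z_\kappa$ are finite dimensional. The sum $d(\kappa)$ of their dimensions is the largest dimension of a subspace of $\mathcal Z_\kappa$ on which $F_\kappa\le0$.

Identify triples for different $\kappa$ through $(h,X\chi/\beta,\xi)$. Then $e\,dv/\beta$, $\varrho/D$, $\delta s$ and $\delta j/f$ are independent of $\kappa$. By (A1) and (F1–2), the coefficients in (3.9), (3.14), (3.15) and $\ell$ are continuous in $\kappa$, in the weighted supremum norms used to bound them. So the norms $\|\cdot\|_*$ are locally uniformly equivalent. On this fixed space, $\hat U$, the constraint and $\operatorname{div}h^\circ$ are norm-continuous in $\kappa$.

A negative subspace for $F_{\kappa_0}$ can be moved into the domain of $F_\kappa$ by a small conformal correction, using (3.19). Thus
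$$n^-(F_\kappa)\ge n^-(F_{\kappa_0})\qquad\text{near }\kappa_0.$$

Next let $\kappa_i\to\kappa_0$, and suppose $F_{\kappa_i}\le0$ on a subspace of $\mathcal Z_{\kappa_i}$ of dimension $d$. By (5.2), these subspaces have bounded bases that are orthonormal for $[\,\cdot\,]$. Along a subsequence the bases converge weakly to elements of $\mathcal Z_{\kappa_0}$, which are still orthonormal by compactness.

Let $\hat q_i\rightharpoonup\hat q$ be a fixed linear combination of the basis vectors. Then
$$0\ge F_{\kappa_i}(\hat q_i)=\hat U_{\kappa_0}(\hat q)+\hat U_{\kappa_0}(\hat q_i-\hat q)+o(1).$$
For $\hat q_i-\hat q$, the component $\nu$ and all three error terms in (4.2) tend to zero. So $\liminf\hat U_{\kappa_0}(\hat q_i-\hat q)\ge0$, and $F_{\kappa_0}(\hat q)\le0$. This proves that $d(\kappa)\le d(\kappa_0)$ near $\kappa_0$. Therefore
$$n^-(F_\kappa)+1\le d(\kappa)\le d(\kappa_0)=n^-(F_{\kappa_0})+1,$$
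and the two bounds on $n^-(F_\kappa)$ agree. ∎

**Theorem 5.1.** *Assume (A1–3) and (F1). Call $\kappa_0$ a turning point if $\mathcal N'(\kappa_0)=0$ and $\mu'(\kappa_0)\ne0$.*

*i) Near a turning point, every star with $\mu'\mathcal N'>0$ has exponentially growing axisymmetric perturbations.*

*ii) Assume also (F2–3). Then the number $n^u(\kappa)$ of growing modes is finite, and it is constant on each interval on which $\mathcal N'\ne0$. Near a turning point there is an integer $n_0\ge0$ such that*
$$n^u(\kappa)=\begin{cases}n_0,&\mu'\mathcal N'<0,\\ n_0+1,&\mu'\mathcal N'>0.\end{cases}$$

**Proof.** i) We use Sorkin's test vector [22], in the form given in [19]. By (3.19) there is $\hat z=(\psi g,1)\in\hat{\mathcal C}$, with $\|\nabla\psi\|$ and $\hat U(\hat z)$ bounded for $\kappa$ near $\kappa_0$. Then $q=\hat t-\mathcal N'\hat z$ lies in $\mathcal C_*$, and (5.1) gives
$$U(q)=\mu'\mathcal N'-2\mu'\mathcal N'+\mathcal N'^2\,\hat U(\hat z)=-\mu'\mathcal N'+O(\mathcal N'^2).$$
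This is negative if $\kappa$ is close to $\kappa_0$ and $\mu'\mathcal N'>0$. So $n^u\ge1$ by Lemma 5.1, and Theorem 3.1 gives exponential growth.

ii) By Theorem 4.1, $n^u$ is finite and counts growing modes. If $\mathcal N'\ne0$, then $\hat t\notin\mathcal C_*$, so by (F3) the kernel of $U|_{\mathcal C_*}$ is $\mathcal G_*$. Lemma 5.2 shows that $n^u$ is locally constant there.

At a turning point, (5.1) and (F3) show that the kernel of $\hat U|_{\hat{\mathcal C}}$ is $\mathcal G_*$. So its index has a constant value $\hat n$ nearby. At nearby $\kappa$ with $\mathcal N'\ne0$, the splitting $\hat{\mathcal C}=\mathcal C_*\oplus\mathbb R\hat t$ is $\hat U$-orthogonal, and $\hat U(\hat t)=\mu'\mathcal N'$. Hence $n^u=\hat n$ where $\mu'\mathcal N'>0$, and $n^u=\hat n-1$ where $\mu'\mathcal N'<0$. Finally $\hat n\ge1$, because at $\kappa_0$ we have $\hat U(\hat t)=0$ and $\hat U(\hat t,\hat z)=\mu'\ne0$. Take $n_0=\hat n-1$. ∎

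**Remark 5.1.** Suppose that the total angular momentum is constant, and that $\mu'<0$ at a nondegenerate maximum of the mass. By i), the stars just beyond the maximum are exponentially unstable. Under (F2–3), a sequence that starts with a stable star and has $M'>0$ up to this maximum is stable before it, and has exactly one growing mode just after it.

**Remark 5.2.** Along a sequence of uniformly rotating stars, the distribution of $j$ generally changes. Theorems 3.1 and 4.1 apply to each star of such a sequence, but Theorem 5.1 does not apply to the sequence. Numerical studies have placed its dynamical threshold before the mass maximum [23] and, more recently, after it [9]. We do not settle that question here.
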